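# Concentration with exponent 3/2 in random regular graphs via exchanges of trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an isomorphism-invariant function of a random $d$-regular graph on $n$ vertices that is Lipschitz in the edit distance, such as the independence number or the maximum cut. The martingale method bounds the probability of a deviation $\varepsilon n$ by $\exp(-c\varepsilon^2n)$. We show that, for every fixed $d\ge3$, the optimal exponent of $\varepsilon$ over this class is $3/2$. We also show that the largest variance in the class has exact order $n/(\log n\log\log n)$. As an application, we prove a prediction of Parisi and Rizzo: the replica expansion of the $\pm1$ spin glass on a random regular graph has no quadratic term.

## 1 Introduction

### 1.1 Motivation: fluctuations of graph parameters

Let $G$ be a uniformly random simple $d$-regular graph on $n$ vertices. Many quantities attached to $G$ change by a bounded amount when one edge is added or removed. Examples are the independence and domination numbers, the maximum cut, the minimum bisection, and the free energies of spin systems with bounded interactions. Every such quantity $f$ satisfies the martingale bound
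$$\Pr[|f(G)-\mathrm Ef(G)|\ge t]\le C\exp(-ct^2/n).\tag{1}$$
See Wormald (1999, Theorem 2.19), and Maurey (1979) for the underlying argument on permutations.

The bound (1) is sharp for the number of edges inside $\{1,\dots,\lfloor n/2\rfloor\}$. That function depends on the labels of the vertices, whereas the examples above do not. Almost all vertices of $G$ have the same local neighbourhood, so an unlabelled regular graph has no evident source of fluctuations of order $\sqrt n$. This raises the problem of finding the correct replacement for (1) under isomorphism invariance.

### 1.2 Background and challenges

To our knowledge, (1) has remained the best published bound for the whole class, and it is the one used in recent work (Aronow and Lopatto, 2026; Liu and Lopatto, 2026). More is known when a model can be solved. Ding et al. (2016) prove that the independence number has bounded fluctuations if $d$ is large, and they ask what happens for small $d$.

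Statistical physics suggests that (1) is far from the truth. Following numerical work of Bouchaud et al. (2003), Parisi and Rizzo (2010) predicted that the free energy of the $\pm1$ spin glass on a random regular graph has a non-quadratic rate function. They attributed this to local homogeneity. Related rigorous results concern fully connected Gaussian models: see Chatterjee (2014) for the variance and Chen et al. (2026) for large deviations. Those arguments use Gaussian disorder and the form of the Hamiltonian, which a general graph parameter does not offer. For other settings in which symmetry improves a functional inequality, see Bourgain and Kalai (1997) and Barthe and Cordero-Erausquin (2013).

### 1.3 Preview of our contributions

We prove a tail inequality for all invariant Lipschitz functions. At linear scale it replaces $\varepsilon^2$ by $\varepsilon^{3/2}\sqrt{\log(1/\varepsilon)}$. A vector relaxation of the maximum cut shows that the exponent $3/2$ cannot be lowered. Near the mean the inequality has variance proxy $n/(\log n\log\log n)$, and a cycle packing number has variance of exactly this order.

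The proof starts from a simple identity. Switching two edges has the same effect, up to isomorphism, as switching all corresponding edges at any fixed depth in the trees behind them. Together with the cube inequality of Enflo (1969), this gives a curvature estimate for the switching dynamics, in the spirit of Bakry and Émery (1985) and Caputo et al. (2009). Under a tilt $e^{\theta f}$ the identity can be used down to depth $\min\{\log n,1/\theta\}$, which produces the exponent $3/2$. The additional logarithm comes from a version of the Fourier tail bound of Dinur et al. (2007).

## 2 Concentration of Lipschitz parameters

### 2.1 A tail inequality

Fix $d\ge3$, and let $n>d$ with $dn$ even. Throughout, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. We set $\omega(x)=x\log(1+x)$.

**Definition 1.** A *Lipschitz parameter* is a real function $f$ on the simple $d$-regular graphs on $[n]$ that is constant on isomorphism classes and satisfies $|f(G)-f(G')|\le|E(G)\triangle E(G')|$. We write $\mathcal F_n$ for the set of Lipschitz parameters.

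**Theorem 1.** *For every $f\in\mathcal F_n$ we have $\operatorname{Var}f(G)\le Cn/\omega(\log n)$, and for every $t>0$*
$$\Pr[|f(G)-\mathrm Ef(G)|\ge t]\le C\exp\left(-c\min\left\{\frac{t^2\,\omega(\log n)}{n},\ \frac{t^{3/2}\sqrt{\log(2+n/t)}}{\sqrt n}\right\}\right).\tag{2}$$

The proof is in Appendix A.1.

### 2.2 Optimality of the exponent and of the variance

The next theorem identifies the large deviation exponent of the class. Let
$$\mathcal I_n(\varepsilon)=-\frac1n\log\ \sup_{f\in\mathcal F_n}\Pr[f(G)-\mathrm Ef(G)\ge\varepsilon n].$$

**Theorem 2.** *For all sufficiently small $\varepsilon>0$,*
$$c\,\varepsilon^{3/2}\sqrt{\log(1/\varepsilon)}\le\liminf_{n\to\infty}\mathcal I_n(\varepsilon)\le\limsup_{n\to\infty}\mathcal I_n(\varepsilon)\le C\varepsilon^{3/2}\log(1/\varepsilon).$$

The proof is in Appendix A.2. The example is a variant of the vector relaxations studied by Montanari and Sen (2016). It deviates when an eigenvalue leaves the bulk of the spectrum, and $3/2$ is also the exponent of that event for Gaussian matrices (Ben Arous et al., 2001). Our change of measure is related to the tilting of Guionnet and Husson (2020) and to the entropy calculations of Backhausz and Szegedy (2019).

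At the other end of the range of $t$, the order is exact.

**Theorem 3.** *For all sufficiently large $n$,*
$$\frac{c\,n}{\log n\log\log n}\le\sup_{f\in\mathcal F_n}\operatorname{Var}f(G)\le\frac{C\,n}{\log n\log\log n}.$$

The proof is in Appendix A.3. As in Bollobás (1988), we make a subgraph count Lipschitz by passing to a packing number.

## 3 Applications

### 3.1 The spin glass on a random regular graph

Give the edges of $G$ independent uniform signs $J_e$. For $\beta>0$ let
$$Z=\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\beta\sum_{uv\in E(G)}J_{uv}\sigma_u\sigma_v\Big),\qquad f_\beta=\beta^{-1}\log Z,$$
and let $f_\infty=\lim_{\beta\to\infty}f_\beta$. Parisi and Rizzo (2010) predicted that the large $n$ limit of $n^{-1}\log\mathrm EZ^r$ has no term in $r^2$. Taking $\theta=\beta r$ below proves this at every degree and temperature.

**Proposition 1.** *For every $\beta\in(0,\infty]$ and $0<|\theta|\le1/4$,*
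$$0\le\limsup_{n\to\infty}\frac1n\log\mathrm E\,e^{\theta(f_\beta-\mathrm Ef_\beta)}\le\frac{C|\theta|^3}{\log(1/|\theta|)}.$$

The proof is in Appendix A.4.

### 3.2 Distance to a rare property

Fix $\delta>0$, and let $\mathcal A_n$ be an isomorphism-invariant property with probability at least $e^{-\delta n}$. The edit distance $f$ to $\mathcal A_n$ is a Lipschitz parameter that vanishes on $\mathcal A_n$. Taking $t=\mathrm Ef$ in (2) gives $\limsup\mathrm Ef/n\le C\delta^{2/3}$. By the variance bound, with high probability $G$ can be given the property by changing $C\delta^{2/3}n$ edges. The martingale bound gives $C\delta^{1/2}n$.

## 4 Discussion

Theorems 2 and 3 determine the large deviation exponent and the order of the variance. The two bounds in Theorem 2 still differ by a factor $\sqrt{\log(1/\varepsilon)}$, and we do not prove that (2) is sharp at intermediate scales. Particular parameters may be more concentrated than the worst case. For the spin glass, Parisi and Rizzo also predict that the first nonlinear term has order $r^6$ for $r>0$. Proposition 1 does not reach this finer statement.

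---

# Supplementary material

## A Proofs

Put $q=d-1$ and $D=dn$. A *pairing* $M$ is a perfect matching of the set $H=[n]\times[d]$ of half-edges, and $\mathbb P$ is the uniform law on pairings. The multigraph of $M$ is simple with probability at least some $p_d>0$, and conditionally on this it has the law of $G$ (Wormald, 1999).

Permutations $\pi$ of $H$ act on pairings. Write $h^\pi(M)=h(\pi M)$ and $\Delta_\pi h=h^\pi-h$. The letter $\tau$ denotes a transposition, and $\Delta_{xy}=\Delta_{(x\,y)}$. The switching generator is
$$\mathcal L=D^{-1}\sum_\tau\Delta_\tau .$$
It commutes with every map $h\mapsto h^\pi$.

A *relabelling* is a permutation of $H$ that permutes the sets $\{v\}\times[d]$. A function $g$ is *admissible* if it is invariant under relabellings and $|\Delta_\tau g|\le1$ for all $\tau$. For $\theta\in[0,1]$, a probability $\nu$ on pairings is *$\theta$-regular* if it is invariant under relabellings and $\nu(\tau M)\le e^\theta\nu(M)$ for all $\tau,M$.

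### A.1 Proof of Theorem 1

We first prove a curvature estimate for $\theta$-regular measures. We then integrate it along the switching dynamics.

#### Three lemmas

Fix a $\theta$-regular $\nu$. For a partial pairing $T$, call a half-edge *free* if $T$ does not cover it. Write $\mathrm E_T=\mathrm E_\nu[\,\cdot\mid T\subset M]$ and $\|h\|_T^2=\mathrm E_Th^2$, omitting $T$ when it is empty. If $\pi=\tau_1\cdots\tau_j$ is a product of transpositions of free half-edges, then telescoping gives
$$\|\Delta_\pi h\|_T\le e^{j\theta}\sum_{i\le j}\|\Delta_{\tau_i}h\|_T.\tag{A.1}$$

**Lemma A.1.** *Let $W$ be a set of at most $n/4$ vertices that contains the vertices of $T$ and of a free half-edge $z$. Let $h\ge0$ be invariant under the relabellings that fix all half-edges at $W$. If $z'$ is at a vertex outside $W$, then with $\delta=C|W|/n$,*
$$\mathrm E_Th\ge(1-\delta)\,\mathrm E_{T+zz'}h,\qquad|\mathrm E_Th-\mathrm E_{T+zz'}h|\le\delta\max h.$$

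*Proof.* The transposition $(z_1\,z_2)$ maps the pairings containing $T+zz_1$ onto those containing $T+zz_2$. So the conditional probabilities of the possible partners of $z$ differ by a factor at most $e^\theta$, and the partner lies at $W$ with probability $\delta'\le\delta$. Any two partners outside $W$ are exchanged by a relabelling that preserves $\nu,T,z$ and $h$. Thus $\mathrm E_Th$ is a mixture of $\mathrm E_{T+zz'}h$ and a number in $[0,\max h]$, with weights $1-\delta'$ and $\delta'$. ∎

We refer to repeated use of this lemma as *growing* or *pruning* trees. For bounded $h$ and $j$ vertices in total, the error is $O(j^2/n)$.

**Lemma A.2.** *Let $W$ be a set of at most $n/4-3$ vertices that contains the vertices of $T$ and of a free half-edge $z$. Let $u$, with $|u|\le2$, be invariant under the relabellings that fix all half-edges at $W$. Take three vertices outside $W$. The first carries a half-edge $p$, and the other two carry $z_0,\dots,z_q$ and $p_0,\dots,p_q$. Put $T'=T+zz_0$ and $K=\|\Delta_{z_1p_1}\Delta_{z_2p_2}u\|^2_{T'}$. Then, up to additive errors $C|W|/n$,*
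$$e^{-C\theta}\|\Delta_{zp}u\|_T^2+cK\ \le\ q\|\Delta_{z_1p_1}u\|^2_{T'}\ \le\ e^{C\theta}\|\Delta_{zp}u\|_T^2+CK.$$

*Proof.* Let $\sigma=\prod_{i=1}^q(z_i\,p_i)$. The permutation $(z_0\,p_0)\sigma$ is a relabelling, so $u^{(z_0p_0)}=u^\sigma$. If $M$ contains $zz_0$ and $pp_0$, then $(z\,p)M=(z_0\,p_0)M$, and hence $\Delta_{zp}u(M)=\Delta_\sigma u(M)$. Growing these two edges and then pruning the vertex of $p$ gives
$$\|\Delta_{zp}u\|^2_T=\|\Delta_\sigma u\|^2_{T'}+O(|W|/n).$$

The transpositions $(z_i\,p_i)$, $1\le i\le q$, generate a cube $\{\pm1\}^q$. For a function $U$ on this cube with the uniform measure, Fourier expansion gives
$$\sum_i\mathrm E(\Delta_iU)^2-\mathrm E(\Delta_\sigma U)^2=4\sum_S\big(|S|-\mathbf 1_{|S|\text{ odd}}\big)\hat U(S)^2.$$
The coefficient vanishes for $|S|\le1$ and is positive otherwise. So the right side lies between two constant multiples of
$$\sum_{i<j}\mathrm E(\Delta_i\Delta_jU)^2=16\sum_S\binom{|S|}2\hat U(S)^2.$$
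Apply this to $U(\pi)=u(\pi M)$ and average over $M$. The measure $\nu(\cdot\mid T')$ is within a factor $e^{q\theta}$ of its average over the cube. By symmetry, all indices $i$, and all pairs $i<j$, contribute equally. ∎

For a function $U$ of i.i.d. variables $\zeta_1,\dots,\zeta_N$, let $U=\sum_SU_S$ be its Hoeffding decomposition. Put $w(U)=\sum_{|S|\ge2}\mathrm EU_S^2$ and $\operatorname{Inf}_iU=\sum_{S\ni i}\mathrm EU_S^2$. Then $2\operatorname{Inf}_iU$ is the mean square change of $U$ when $\zeta_i$ is resampled, and
$$w(U)\le\sum_i\operatorname{Inf}_iU-\operatorname{Var}U.\tag{A.2}$$

**Lemma A.3.** *Let $N\ge2$ and $|U|\le1$. Suppose that $U$ is invariant under a transitive group of permutations of its arguments and that $w(U)\le N^{-1/2}$. Then $\operatorname{Var}U\le C/\log N$.*

*Proof.* By transitivity, the first-order part of $U$ is $\sum_i\phi(\zeta_i)$ for a single centred function $\phi$. Replacing $U$ by $-U$ if necessary, assume $v:=N\mathrm E\phi_+^2\ge N\mathrm E\phi^2/2$. It suffices to bound $v$, and we may assume $v\ge36/N$. Put $\gamma=6/v$, so that $\gamma\mathrm E\phi_+\le1$. The probability density
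$$R=\prod_i\frac{1+\gamma\phi_+(\zeta_i)}{1+\gamma\mathrm E\phi_+}$$
satisfies $\mathrm E[R\sum_i\phi(\zeta_i)]\ge\gamma v/2=3$ and $\mathrm ER^2\le(1+\gamma^2v/N)^N\le e^{36/v}$. By Cauchy–Schwarz,
$$1\ge\mathrm E[RU]\ge-1+3-N^{-1/4}e^{18/v}.$$
Hence $v\le72/\log N$. ∎

#### The curvature estimate

Let $g$ be admissible, let $x,y$ be half-edges at distinct vertices, and put
$$u=\Delta_{xy}g,\qquad a=\|u\|^2,\qquad b=D^{-1}\sum_\tau\|\Delta_\tau u\|^2.\tag{A.3}$$

**Lemma A.4.** *There is $k_0=k_0(d)$ such that the following holds for every integer $k\ge k_0$ with $k\theta\le1$ and $q^{3k}\le n^{1/10}$:*

*i) $a\le Cb/k+Cn^{-1/2}$;*

*ii) if $b\le k^{3/2}$, then $a\le C/\log k$.*

*Proof.* Let $T_\ell$ be a path on $\ell$ vertices, with $x$ free at its first vertex and $y$ at a vertex off the path. Define
$$I_\ell=q^{\ell-1}\|\Delta_{zp}u\|^2_{T_\ell},\qquad K_\ell=q^{\ell-1}\|\Delta_{z_1p_1}\Delta_{z_2p_2}u\|^2_{T_{\ell+1}}.$$
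Here $z$, or $z_1,z_2$, are free half-edges other than $x$ at the last vertex of the path. The half-edges $p$, or $p_1,p_2$, are at one further vertex. By invariance these quantities do not depend on the labels. In Steps 1–3 each error from growing or pruning is $O(n^{-2/3})$, including the weights $q^\ell$. Since $k\le\log n$, their sums are $O(n^{-1/2})$, and we write $\eta$ for any such term.

*Step 1: $a\le CI_1$.* Let $x_1,\dots,x_q$ and $y_1,\dots,y_q$ be the other half-edges at the vertices of $x$ and $y$, and let $\sigma=\prod_i(x_i\,y_i)$. Since $(x\,y)\sigma$ is a relabelling, $u^\sigma=-u$. Write $(x_i\,y_i)=(x_i\,p)(y_i\,p)(x_i\,p)$. Then (A.1) gives $2\|u\|=\|\Delta_\sigma u\|\le C\sqrt{I_1}$.

*Step 2: recursions.* Apply Lemma A.2 to $u$ at the pair $z,p$. Apply it also to $\Delta_{z_1p_1}\Delta_{z_2p_2}g$ at the pair $x,y$. For $\ell\le3k$ we obtain
$$e^{-C\theta}I_\ell+cK_\ell-\eta\le I_{\ell+1}\le e^{C\theta}I_\ell+CK_\ell+\eta,\qquad K_{\ell+1}\ge e^{-C\theta}K_\ell-\eta.\tag{A.4}$$

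*Step 3: summation over a tree.* Grow the complete $q$-ary tree $T$ with $3k$ generations rooted at the vertex of $x$, leaving $x$ free. The first inequality of Lemma A.1 gives
$$b\ge\frac1{2D}\sum_\tau\|\Delta_\tau u\|_T^2 .$$
Generation $\ell$ has $q^\ell$ half-edges $z$ pointing away from $x$. For each of them and at least $D/2$ choices of $p$, pruning gives $\|\Delta_{zp}u\|_T^2=q^{1-\ell}I_\ell+O(n^{-4/5})$. Therefore $\sum_{\ell\le3k}I_\ell\le Cb+\eta$.

Since $k\theta\le1$, iterating (A.4) up to $3k$ times loses only a constant factor. Comparing $I_\ell$ with $I_{2k+1},\dots,I_{3k}$ gives
$$I_\ell\le Cb/k+\eta\qquad(\ell\le2k).$$
With Step 1 this proves i). For $\ell\le k$, (A.4) also gives
$$I_{2k}\ge c\sum_{j=k}^{2k-1}K_j-\eta\ge ckK_\ell-\eta,$$
so $K_\ell\le Cb/k^2+\eta$. Using $I_1\le4$ and the upper bound in (A.4), we find
$$I_{r+1}\le I_1+Cr\,(1/k+b/k^2)+\eta\qquad(r\le k).\tag{A.5}$$

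*Step 4: passage to a product space.* Assume $b\le k^{3/2}$. Choose the least $r$ such that $N=q^r\ge k^{1/10}$. Then (A.5) gives $I_{r+1}\le I_1+C/N$.

Start from the half-edges $x,y,z,p$ that define $I_1$. Attach to each of $z$ and $p$ a complete $q$-ary tree with $r$ generations of new vertices, and call the resulting partial pairing $T$. The two trees have free half-edges $Z=\{z_1,\dots,z_N\}$ and $p_1,\dots,p_N$. Put $\sigma=\prod_i(z_i\,p_i)$. For $M\supset T$, the relabelling that exchanges the two trees maps $(z\,p)M$ to $\sigma M$.

Enlarge $\{p_1,\dots,p_N\}$ to a set $P$ of $N^4$ half-edges, the added ones lying at distinct new vertices. Let $p'$ be one of those added. Growing and pruning give
$$\|\Delta_\sigma u\|_T^2=I_1+\eta,\qquad N\|\Delta_{z_1p'}u\|_T^2=I_{r+1}+\eta.\tag{A.6}$$

We next check that $u$ is nearly invariant under permutations of $P$. Let $o$ be a half-edge at an unused vertex, and let $e\in P$. At least $cn^2$ terms in the sum defining $b$ equal $\|\Delta_{eo}u\|^2$. By pruning,
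$$\|\Delta_{eo}u\|_T^2\le C(b+N^2)/n\le Cn^{-1/2}.$$
Every permutation of $P$ is a product of at most $3N^4$ transpositions $(e\,o)$. Let $\bar u$ be the average of $u^\pi$ over all permutations $\pi$ of $P$. Then (A.1) gives $\|u-\bar u\|_T\le CN^{-2}$.

Let $\nu_*$ be the average of $\nu(\cdot\mid T)$ over all permutations of $Z\cup P$, and let $\|\cdot\|_*$ be its $L^2$ norm. Since $\theta N^4\le CN^{-2}$, the ratio of the two measures is $1+O(N^{-2})$. Thus (A.6) becomes
$$\|\Delta_\sigma\bar u\|_*^2=I_1+O(1/N),\qquad N\|\Delta_{z_1p'}\bar u\|_*^2=I_{r+1}+O(1/N).\tag{A.7}$$

For $M\supset T$ and $\zeta\in(Z\cup P)^N$ with distinct entries, put $U_M(\zeta)=\bar u(\pi M)$, where $\pi$ is any permutation of $Z\cup P$ with $\pi(\zeta_i)=z_i$ for all $i$. The value does not depend on the choice of $\pi$. Put $U_M(\zeta)=0$ if two entries coincide. An automorphism of the first tree preserves $\bar u$, and it acts on pairings containing $T$ through its restriction to $Z$. Hence $U_M$ is invariant under a transitive group.

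Draw $M$ from $\nu_*$, and draw $\zeta,\zeta'$ independently and uniformly. Their $2N$ entries are distinct except with probability $O(N^{-2})$. When they are distinct, $\pi M$ has law $\nu_*$ and the $\pi(\zeta_i')$ are distinct elements of $P$. Replacing $\zeta_i$ by $\zeta_i'$ multiplies $\pi$ on the left by $(z_i\ \pi(\zeta_i'))$. Resampling all coordinates, or one at a time, we get from (A.7)
$$2\,\mathrm E\operatorname{Var}U_M=I_1+O(1/N),\qquad2\,\mathrm E\sum_i\operatorname{Inf}_iU_M=I_{r+1}+O(1/N).$$
By (A.2), $\mathrm Ew(U_M)\le C/N$. So $w(U_M)\le N^{-1/2}$ except with probability $CN^{-1/2}$. Lemma A.3 gives $I_1\le C/\log N$, and Step 1 completes the proof of ii). ∎

#### Integration along the dynamics

We claim that, under $\mathbb P$, every admissible $g$ and every $\theta\in(0,1]$ satisfy
$$\Lambda(\theta):=\log\mathrm Ee^{\theta(g-\mathrm Eg)}\le\frac{Cn\theta^2}{\omega(\kappa)},\qquad\kappa=\min\{\log n,1/\theta\}.\tag{A.8}$$

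Let $F_0=e^{\theta g}/\mathrm Ee^{\theta g}$ and $F_s=e^{s\mathcal L}F_0$. The semigroup is positive and commutes with permutations. Hence $\nu_s=F_s\mathbb P$ is $\theta$-regular and $g_s=\theta^{-1}\log F_s$ is admissible. Let $a(s),b(s)$ be the quantities (A.3) for $\nu_s$ and $g_s$.

For a probability density $F$ write $\operatorname{Ent}F=\mathrm E[F\log F]$. Gao and Quastel (2003) prove that, on the symmetric group of degree $D$,
$$\operatorname{Ent}F\le\frac CD\sum_\tau\mathrm E[\Delta_\tau F\,\Delta_\tau\log F],\tag{A.9}$$
with an absolute constant. The inequality passes to pairings through the map $\pi\mapsto\pi M_0$. Moreover,
$$-\frac{\mathrm d}{\mathrm ds}\operatorname{Ent}F_s=\frac1{2D}\sum_\tau\mathrm E[\Delta_\tau F_s\,\Delta_\tau\log F_s]\le Cn\theta^2a(s).$$
Thus $\operatorname{Ent}F_1\le e^{-c}\operatorname{Ent}F_0$, and
$$\operatorname{Ent}F_0\le Cn\theta^2\int_0^1a(s)\,\mathrm ds.\tag{A.10}$$

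Put $R=F_s^{(x\,y)}/F_s=e^{\theta\Delta_{xy}g_s}$ and
$$\chi(s)=\theta^{-2}\mathrm E[F_s(R-1)^2]=\theta^{-2}(\mathrm E[F_sR^2]-1).$$
Then $ca(s)\le\chi(s)\le Ca(s)$. Both $F_s$ and $RF_s$ evolve under $\mathcal L$, so
$$\theta^2\chi'(s)=\mathrm E[2R\,\mathcal L(RF_s)-R^2\mathcal LF_s]=-\frac1D\sum_\tau\mathrm E[F_s(\Delta_\tau R)^2]\le-c\theta^2b(s).$$
Consequently $\int_s^\infty b\le Ca(s)\le C$ for every $s\ge0$.

Take $k=\lfloor\kappa/(30\log q)\rfloor$, and suppose first that $k\ge k_0$. There is $s_0\le Ck^{-3/2}$ with $b(s_0)\le k^{3/2}$. Lemma A.4 ii) gives $a(s_0)\le C/\log k$. Lemma A.4 i) then gives
$$\int_0^1a\le s_0+\frac Ck\int_{s_0}^\infty b+Cn^{-1/2}\le\frac C{k\log k}\le\frac C{\omega(\kappa)}.$$
If $k<k_0$, the same final bound follows from $a\le1$. Now $(\Lambda(\theta)/\theta)'=\theta^{-2}\operatorname{Ent}F_0$, and $\kappa$ is nonincreasing in $\theta$. Integrating (A.10) over $\theta$ proves (A.8).

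#### Conclusion

Extend $f\in\mathcal F_n$ to pairings by
$$\tilde f(M)=\min_{G'}\{f(G')+\operatorname{dist}(M,G')\},$$
where $G'$ ranges over simple $d$-regular graphs and dist is the edit distance between multigraphs. Then $\tilde f$ agrees with $f$ on simple pairings, and $\pm\tilde f/4$ is admissible. Letting $\theta\to0$ in (A.8) gives $\operatorname{Var}\tilde f\le Cn/\omega(\log n)$.

For the tails, we may assume $\varepsilon=t/n\le d$. The right side of (A.8) equals
$$Cn\max\left\{\frac{\theta^2}{\omega(\log n)},\ \frac{\theta^3}{\log(1+1/\theta)}\right\}.$$
Choose
$$\theta=c_1\min\{\varepsilon\,\omega(\log n),\sqrt{\varepsilon\log(2+1/\varepsilon)}\}.$$
For small $c_1=c_1(d)$ we have $\theta\le1$ and $\Lambda(\theta)\le\theta t/8$. Markov's inequality gives (2) for $\tilde f$ under $\mathbb P$.

Conditioning on simplicity multiplies probabilities and second moments by at most $1/p_d$. It therefore moves the mean by at most $C\sqrt{n/\omega(\log n)}$. The minimum in (2) is bounded at that scale, and it decreases by a factor at most $4$ when $t$ is halved. Adjusting the constants proves Theorem 1. ∎

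### A.2 Proof of Theorem 2

The lower bound on $\mathcal I_n$ follows from Theorem 1. For the upper bound, fix a small $s>0$ and let $m=\lceil C_0\log(1/s)\rceil$, with $C_0=C_0(d)$ large. In this section $A$ denotes *minus* the adjacency operator. Define
$$f=\max\Big\{\tfrac12\langle w,Aw\rangle-\sqrt q\sum_v|w_v|^2:\ w_v\in\mathbb R^m,\ |w_v|\le1\Big\}.$$
This is a Lipschitz parameter with $0\le f\le dn/2$, and it is also defined on multigraphs. By Friedman (2008), the smallest adjacency eigenvalue of $G$ is at least $-2\sqrt q-o(1)$ with high probability. Hence $\mathrm Ef(G)=o(n)$. We construct a law with relative entropy $O(ms^3n)$ under which $f\ge s^2n/12$.

#### A Gaussian field on the tree

Put
$$\rho=e^s/\sqrt q,\qquad\rho'=e^{-s}/\sqrt q,\qquad\lambda=q\rho+1/\rho=q\rho'+1/\rho'=2\sqrt q\cosh s.$$
Let $\mu$ be the spectral measure of $A$ at the root $o$ of the $d$-regular tree. This is the Kesten–McKay law, supported on $[-2\sqrt q,2\sqrt q]$. The kernel $\Sigma_\rho(u,v)=(-\rho)^{\operatorname{dist}(u,v)}$ satisfies
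$$(\lambda-A)\Sigma_\rho=(1/\rho-\rho)\,\mathrm{Id},\tag{A.11}$$
and the same holds for $\rho'$. The columns of $\Sigma_{\rho'}$ are square summable, so $\int(\lambda-x)^{-1}\mathrm d\mu=(1/\rho'-\rho')^{-1}$. This holds for every $\rho'\in(0,1/\sqrt q)$ with the corresponding $\lambda$. Integration gives
$$\int\log(\lambda-x)\,\mathrm d\mu=-\log\rho'-\frac{q-1}2\log(1-\rho'^2).\tag{A.12}$$

The measure $(1/\rho-\rho)(\lambda-x)^{-1}\mu(\mathrm dx)$ has mass strictly less than one. Complete it to a probability $\sigma$ by adding an atom at $\lambda$. By (A.11), the moments of $\sigma$ and the numbers $(A^j\Sigma_\rho)(o,o)$ satisfy the same recursion, so they agree.

Let $X$ be the $\mathbb R^m$-valued Gaussian Markov field on the tree with covariance $\Sigma_\rho\otimes\mathrm{Id}_m$. Its coordinates are independent, and for polynomials $P_1,P_2$,
$$\mathrm E\langle(P_1(A)X)_o,(P_2(A)X)_o\rangle=m\int P_1P_2\,\mathrm d\sigma.\tag{A.13}$$

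#### Planting the field

Partition $\mathbb R^m$ into finitely many cells of positive Gaussian masses $\pi_i$. Let $Q_{ij}>0$ be the joint law of the cells of $X$ at two neighbours. Draw independent standard Gaussian vectors $X_1,\dots,X_n$, and let $n_i$ be the number of them in cell $i$.

If $|n_i-n\pi_i|\le n^{2/3}$ for all $i$, choose symmetric integers $N_{ij}=DQ_{ij}+O(n^{2/3})$ with $N_{ii}$ even and $\sum_jN_{ij}=dn_i$. To obtain them, round the off-diagonal entries to even integers, add one along a pairing of the cells with $dn_i$ odd, and put the remainders on the diagonal. Draw $M$ uniformly among the pairings in which exactly $N_{ij}$ half-edges of cell $i$ have their partner in cell $j$. If the condition on the $n_i$ fails, which has probability $o(1)$, draw $M$ from $\mathbb P$. Let $\nu$ be the law of $M$.

Exploring the neighbourhoods of one or two uniform vertices shows that $(M,X)$ converges locally, in probability, to a field on the tree. In this field the cells form the Markov chain with edge law $Q$. Given the cells, the vectors are independent Gaussians conditioned on their cells. As the partition is refined, its edge density converges in $L^1$ to the Gaussian edge density. So its law on each finite subtree converges in total variation to that of the field above. Degrees are bounded and all marginals are standard Gaussian, so expectations of local quadratic forms converge as well.

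By Stirling's formula and the data processing inequality,
$$\mathrm E\,\mathrm{KL}(\operatorname{Law}(M\mid X)\,\|\,\mathbb P)=\frac D2\sum_{i,j}Q_{ij}\log\frac{Q_{ij}}{\pi_i\pi_j}+o(n)\le-\frac{dnm}4\log(1-\rho^2)+o(n).\tag{A.14}$$
The left side equals $\mathrm{KL}(\nu\|\mathbb P)+I(X;M)$, where $I$ is mutual information.

Let $\psi$ be positive and continuous on $[-d,d]$. Bound the conditional entropy of $X$ given $M$ by its cross entropy with the Gaussian law of precision $\psi(A)\otimes\mathrm{Id}_m$. This gives
$$I(X;M)\ge\tfrac12\big(nm-\mathrm E\langle X,\psi(A)X\rangle+m\,\mathrm E\operatorname{tr}\log\psi(A)\big).$$
Divide by $nm$, let $n\to\infty$, and then refine the partition. By polynomial approximation and (A.13), the right side tends to
$$\tfrac12\Big(1-\int\psi\,\mathrm d\sigma+\int\log\psi\,\mathrm d\mu\Big).$$
Take $\psi(x)=(|\lambda-x|+\delta)/(1/\rho-\rho)$ and let $\delta\downarrow0$. Then $\int\psi\,\mathrm d\sigma\to1$. By (A.12) and (A.14), the resulting upper bound for $\mathrm{KL}(\nu\|\mathbb P)/(nm)$ is
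$$\frac{q-1}4\log\frac{q-e^{-2s}}{q-e^{2s}}-s.$$
This is an odd analytic function of $s$ with derivative zero at $s=0$. Hence, for a sufficiently fine fixed partition and all large $n$,
$$\mathrm{KL}(\nu\|\mathbb P)\le Cms^3n.\tag{A.15}$$

#### The parameter under the planted law

We have $\lambda\ge2\sqrt q+s^2$, and $\sigma$ has an atom at $\lambda$. So there is a polynomial $P$ with
$$\int P^2\,\mathrm d\sigma=1,\qquad\int xP^2\,\mathrm d\sigma\ge2\sqrt q+s^2/2.$$
Put $V=P(A)X$ and $w_v=V_v\mathbf 1\{|V_v|^2\le2m\}/\sqrt{2m}$.

On the Gaussian tree each $V_v$ is standard Gaussian. Without the truncation, (A.13) shows that the mean objective per vertex is at least $s^2/8$. By Cauchy–Schwarz, the truncation changes it by at most
$$C\Pr[|V_o|^2>2m]^{1/2}\le Ce^{-cm}\le s^2/40.$$
The contribution of a vertex is a bounded local function. Thus, for a fine enough partition, $f\ge s^2n/12$ with $\nu$-probability tending to one.

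Under $\nu$ the expected number of loops and parallel edges is bounded in $n$. Let $\mathcal A$ be the event that there are at most $\sqrt n$ of them and that $f\ge s^2n/12$. Then $\nu(\mathcal A)\to1$. The entropy inequality
$$\nu(\mathcal A)\log\frac1{\mathbb P(\mathcal A)}\le\mathrm{KL}(\nu\|\mathbb P)+\log2$$
and (A.15) give $\mathbb P(\mathcal A)\ge e^{-Cms^3n}$.

A pairing in $\mathcal A$ becomes simple after at most $\sqrt n$ transpositions, each switching a loop or parallel edge with a distant ordinary edge. This changes $f$ by at most $4\sqrt n$, and each outcome has $e^{o(n)}$ preimages. Hence
$$\Pr[f(G)-\mathrm Ef(G)\ge s^2n/13]\ge e^{-Cms^3n}$$
for large $n$. Taking $s=\sqrt{13\varepsilon}$ proves Theorem 2. ∎

### A.3 Proof of Theorem 3

The upper bound is part of Theorem 1. For the lower bound we work under $\mathbb P$, with $n$ large. Let $k$ be the least integer such that $\lambda:=q^k/D\ge\log\log n$, and put $B=\lceil30\lambda\rceil$. Then $k\asymp\log n$ and $B\asymp\lambda\asymp\log\log n$.

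Let $Z$ be the number of $k$-cycles. The *load* of an edge is the number of $k$-cycles through it. Let $Y$ be the largest size of a family of $k$-cycles that uses each edge at most $B$ times. Deleting an edge changes $Y$ by at most $B$, so $Y/B\in\mathcal F_n$ and $|\Delta_\tau Y|\le2B$. It suffices to prove that $\operatorname{Var}Y(G)\ge cn\lambda/k$.

#### Counting cycles

Condition on a partial pairing whose size is at most a fixed power of $\log n$. Any $j\le k^2$ further compatible edges are present with probability $(1+O(n^{-2/3}))D^{-j}$. Two given free half-edges can be joined by at most $(Dq)^{j-1}$ paths with $j\le k$ edges. The number of these whose interior vertices avoid the partial pairing is $(1+O(n^{-2/3}))(Dq)^{j-1}$. In particular, the load $X$ of the edge at a fixed half-edge satisfies
$$\mathrm EX\le\lambda(1+O(n^{-2/3})),\qquad\mathrm EZ\le Cn\lambda/k.\tag{A.16}$$

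Now condition on a $k$-cycle $\Gamma$, and let $e,e'$ be edges at distance $j\ge0$ along $\Gamma$. We claim that
$$\mathrm E\big[\#\{k\text{-cycles other than }\Gamma\text{ containing }e,e'\}\mid\Gamma\subset M\big]\le C\lambda q^{-j}+n^{-1/2}.\tag{A.17}$$
The edges that such a cycle shares with $\Gamma$ form $t\ge1$ disjoint paths.

- If $t=1$ and the path has $i>j$ edges, there are at most $2(i-j)$ choices for it. Each contributes at most $2\lambda q^{1-i}$.
- If $t\ge2$, there are at most $(Ck^4)^t$ choices for the shared paths, their order and orientation, and the end half-edges and lengths of the connecting paths. Each contributes at most $2\lambda D^{1-t}$.

Summation proves (A.17). Taking $e=e'$ gives $\mathrm EX^2\le C\lambda^2$.

Let $r$ be the least integer with $q^r\ge k^{20}$. The *middle* of a cycle through $e$ consists of its edges at distance more than $r$ from $e$ along the cycle. Two distinct $k$-cycles through $e$ are *tangled* if one contains an edge from the middle of the other. By (A.17), the expected number of tangled pairs at a fixed half-edge is at most $k^{-19}$.

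To count $B$-tuples of pairwise untangled cycles through $e$, first choose the directions taken by each cycle from the two ends of $e$. There are $q^{2r+2}$ choices per cycle. Reveal the edges on these walks. The middles are then edge-disjoint paths of unrevealed edges, each of length $k-1-2r$, between prescribed half-edges. So the expected number of unordered tuples is at most $2\lambda^B/B!$, and
$$\Pr[X>B]\le k^{-19}+2(e\lambda/B)^B\le2k^{-19}.\tag{A.18}$$

#### Effects of a switching

Write $\Pr'$ and $\mathrm E'$ when $\tau$ is also drawn uniformly, and put $\Delta=\Delta_\tau$. The difference $|\Delta Z|$ is at most the sum of the loads of the removed and added edges, so $\mathrm E'(\Delta Z)^2\le C\lambda^2$. We prove three further estimates, the last for any fixed $\delta>0$:
$$\Pr{}'[\Delta Y\ne\Delta Z]\le k^{-8},\tag{A.19}$$
$$\mathrm E(\mathcal LZ)^2\le Cn\lambda k,\tag{A.20}$$
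$$\Pr{}'[|\Delta Z|\le\delta\sqrt\lambda]\le C\delta+o(1).\tag{A.21}$$

*Proof of (A.19).* Call an edge heavy if its load exceeds $B$, and call a $k$-cycle congested if it contains a heavy edge. Suppose that no removed edge lies on a congested cycle of $M$, and no added edge lies on a congested cycle of $\tau M$. Then the two pairings have the same heavy edges and congested cycles, and hence the same value of $Z-Y$. By double counting, the edge at a fixed half-edge lies on a congested cycle with probability at most $k\,\mathrm E[X\mathbf 1_{X>B}]$. Cauchy–Schwarz and (A.18) give the claim.

*Proof of (A.20).* Since $\mathcal L$ commutes with $\Delta_\tau$ and $\Delta_\tau^2=-2\Delta_\tau$,
$$4D^2\,\mathrm E(\mathcal LZ)^2=\sum_{\tau,\tau'}\mathrm E(\Delta_{\tau'}\Delta_\tau Z)^2.$$
Consider first the triples $(M,\tau,\tau')$ for which the supports of $\tau,\tau'$ intersect or are joined by an edge of $M$. This set is invariant under $M\mapsto\tau'M$, and it contains at most $4D$ choices of $\tau'$ for each $(M,\tau)$. Its contribution is at most $CD^3\lambda^2$.

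For the other triples, a cycle cancels from $\Delta_{\tau'}\Delta_\tau Z$ unless it uses half-edges from both supports. Let $X_{e,e'}$ count the $k$-cycles through $e$ and $e'$. By (A.17), these triples contribute at most
$$CD^2\,\mathrm E\sum_{e\ne e'}X_{e,e'}^2\le CD^2(\mathrm EZ)(k^2+k\lambda)\le CD^3\lambda k.$$

*Proof of (A.21).* We may take $\tau=(x\,y)$ with $x,y$ at distinct vertices. Using Lemma A.1 with $\theta=0$, grow edges $x\bar x$ and $y\bar y$. Then grow complete $q$-ary trees of depth $r$ from their four endpoints, and condition on the resulting forest $T$. This changes the probability in (A.21) by $o(1)$. Each tree has $Q=q^{r+1}$ free half-edges. Call those in the trees at $x,y$ *starts*, and the others *ends*.

A *link* is a path with $k-1-2r$ edges from a start to an end whose interior vertices avoid $T$. Give it sign $-1$ if it joins the trees at $x,\bar x$ or at $y,\bar y$, and sign $+1$ otherwise. For each of the four relevant pairs of trees, the expected number of links is $\lambda(1+O(n^{-2/3}))$.

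Negative links give distinct $k$-cycles destroyed by $\tau$, and positive links give distinct $k$-cycles created by $\tau$. By (A.16) and Lemma A.1, the expected number of other created or destroyed cycles is $o(1)$. So with high probability $\Delta Z$ is the sum of the signs of the links.

The conditional law is invariant under permutations of the starts and of the ends. After uniform permutations of both sets, any two given links both join the trees at $x,\bar x$ with probability at least $1/25$. If they share an edge, they then form a tangled pair. Hence the expected number of pairs of links sharing an edge is $O(k^{-19})$. The expected number of edge-disjoint ordered pairs is at most $16\lambda^2+o(1)$. So the number $S$ of links has mean $4\lambda+o(1)$ and variance $O(\lambda)$. In particular $S\ge\lambda$ with high probability.

Divide the starts into $Q$ couples, each containing one start from either tree. By symmetry, the expected number of pairs of links that begin at the two members of one couple is at most $\mathrm ES^2/(2Q-1)=o(1)$. Thus, with high probability, all links begin in different couples. This event and $S$ are invariant under transposing the members of a couple, which reverses the sign of a link beginning there. Conditionally on an orbit of these transpositions, the signs are independent and uniform. The bound $C/\sqrt S$ on the atoms of their sum proves (A.21).

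#### Conclusion

Let $\iota$ be the indicator that the pairing is simple, and put
$$h=D^{-1}\sum_\tau\iota\,\iota^\tau\Delta_\tau Z.$$
Then $\mathrm Eh=0$, and $h$ vanishes on non-simple pairings. A simple pairing can be made non-simple only by transposing half-edges at vertices within distance two. There are at most $CD$ such transpositions. Hence $\mathrm E'[\iota\,\iota^\tau]\ge p_d-o(1)$. By Cauchy–Schwarz and (A.20),
$$\mathrm Eh^2\le2\,\mathrm E(\mathcal LZ)^2+Cn\lambda^2\le Cn\lambda k.$$
By (A.19) and (A.21), for a small fixed $\delta$,
$$-\mathrm E[Yh]=\frac{D-1}4\,\mathrm E'[\iota\,\iota^\tau\Delta Y\,\Delta Z]\ge\frac{D-1}4\big(\delta^2\lambda(p_d-C\delta-o(1))-CB\lambda k^{-4}\big)\ge cn\lambda.$$
Cauchy–Schwarz now gives
$$\operatorname{Var}Y(G)\ge\frac{(\mathrm E[Yh])^2}{\mathrm Eh^2}\ge\frac{cn\lambda}k.$$
Dividing by $B^2$ proves Theorem 3. ∎

### A.4 Proof of Proposition 1

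We extend (A.8) to pairings with uniform signs on their edges. Permutations of $H$ transport the signs. Let $\varphi_x$ reverse the sign of the edge at $x$, and add the gauge transformations $\prod_{x\text{ at }v}\varphi_x$ to the relabellings. In $\mathcal L$, sum over both $(x\,y)$ and $(x\,y)\varphi_x\varphi_y$. This generator commutes with all permutations and all $\varphi_x$.

The functions $g=\pm f_\beta/4$ are invariant under the enlarged group. They change by at most one under each of these moves and under each $\varphi_x$. The same therefore holds for $g_s$.

Lemma A.1 holds with either sign on the new edge, because a gauge transformation at the new vertex exchanges the two choices. We give every grown edge the sign $+1$. All identities in Lemmas A.2 and A.4 then hold for signed pairings, so their proofs are unchanged, with $b$ still defined by ordinary transpositions. The additional moves contribute nonpositive terms to $\chi'$. Thus $\int_0^1a\le C/\omega(\kappa)$ as before.

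It remains to check (A.10). For $x,y$ at distinct vertices, the two moves are conjugate by a gauge transformation. Only $O(n)$ pairs $x,y$ lie at a common vertex. So the entropy production is at most $C\theta^2(na(s)+1)$.

The dynamics preserve $\prod_eJ_e$. On either level set, a uniform signed pairing is obtained from a fixed positive one by a uniform permutation followed by flips $\xi\in\{\pm1\}^H$, chosen independently and uniformly with prescribed product. We tensorize entropy over the permutation and $\xi$.

- For the permutation, use (A.9). Given $\xi$, each transposition acts as one of the two moves.
- For $\xi$, fix $y$ and use the logarithmic Sobolev inequality on the cube generated by $\varphi_x\varphi_y$, $x\ne y$. Then average over $y$. Each $\varphi_x\varphi_y$ is a product of two moves. Since $\Delta F_s\,\Delta\log F_s\asymp F_s(\Delta\log F_s)^2$, its term is bounded by a constant times theirs.

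This proves the analogue of (A.9) for $F_s$ on each level set. Finally, the conditional expectation of $F_0$ given $\prod_eJ_e$ takes two values whose ratio is at most $e^\theta$, so its entropy is at most $C\theta^2$. Hence (A.10) holds with an additional term $C\theta^2$, and (A.8) follows.

Conditioning on simplicity increases the centred logarithmic moment generating function by at most $O(\sqrt n)$. Apply (A.8) with $4|\theta|$ and let $n\to\infty$ to obtain the upper bound. The lower bound is Jensen's inequality. ∎
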